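# A 0.716-competitive algorithm for the prophet secretary problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the prophet secretary problem has a competitive ratio of at least 0.716. The best previously announced ratio is 0.7005, and no algorithm can exceed 0.7235. Our algorithm is non-adaptive. It accepts each item, conditional on its value, with exactly 0.716 times the probability that the prophet does. The proof uses no computer certificate: its numerical part consists of one logarithm, five tangent lines and six cubic polynomials.

## 1. Introduction

Independent nonnegative random variables $X_1,\dots,X_n$ with known distributions arrive in uniformly random order. On each arrival the algorithm sees the item's index and value. It must accept or reject the item at once, and it may accept at most one item. It is $c$-competitive if its reward satisfies $\mathbb E[\mathrm{ALG}]\ge c\,\mathbb E[X^*]$ on every instance, where $X^*=\max_iX_i$.

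### Previous results

| Ratio | Authors |
|---|---|
| $1-1/e$ | Esfandiari, Hajiaghayi, Liaghat, Monemizadeh [7] |
| $1-1/e+1/400$ | Azar, Chiplunkar, Kaplan [1] |
| 0.669 | Correa, Saona, Ziliotto [5] |
| 0.6724 | Harb [10] |
| 0.688 | Chen, Huang, Li, Tang [4] |
| 0.6902 | Feng, Jin, Wu, Xiang [8] |
| 0.7005 | Li [11] (computer-assisted; see Section 7) |
| **0.716** | **this paper** |

The best upper bound is 0.7235, due to Giambartolomei, Mallmann-Trenn and Saona [9].

### New results

Give each item an independent uniform *remaining time* $U_i\in[0,1]$, and let the items arrive in decreasing order of $U_i$. An algorithm can simulate these times by sorting $n$ uniform numbers in advance.

An *offline rule* sees all the values and selects at most one index $I^*$, possibly at random. Its *interim probabilities* are
$$Y_i=\mathbb P(I^*=i\mid X_i).$$

**Theorem 1.** For all independent $X_1,\dots,X_n$ and every offline rule, there are continuous increasing functions $T_1,\dots,T_n:[0,1]\to[0,1]$ such that the online rule

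> accept the first arriving item $i$ with $0.716\,Y_i>T_i(U_i)$

satisfies $\mathbb P(i\text{ is accepted}\mid X_i)=0.716\,Y_i$ for every $i$.

Take the offline rule that selects the maximum, with ties broken by index. Then $Y_i$ is nondecreasing in $X_i$, so the online rule gives each item a threshold that falls over time. Integrating the guarantee over $\{X_i>x\}$ and summing over $i$ gives the following.

**Corollary 2.** Every prophet secretary instance has a non-adaptive threshold algorithm with $\mathbb P(\mathrm{ALG}>x)=0.716\,\mathbb P(X^*>x)$ for all $x\ge0$. In particular,
$$\mathbb E[\mathrm{ALG}]=0.716\,\mathbb E[X^*].$$

This reduces the gap between the announced lower and upper bounds from 0.023 to 0.0075.

**Information used.** We work in the standard model with known distributions. The algorithms of [8, 11] use only $\mathbb E[X^*]$, and we do not claim 0.716 under that restriction.

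Samples can replace the distributions, however. Cristi and Ziliotto [6] proved that $O(\varepsilon^{-5})$ samples from each distribution suffice to come within $\varepsilon$ of the optimal known-distribution ratio. By Corollary 2, that many samples give ratio $0.716-\varepsilon$.

**Method.** Accepting each item in proportion to its probability of being the maximum is a design principle from order selection. It is implicit in Peng and Tang [12] and Bubna and Chiplunkar [3], and explicit in [13]. There the algorithm chooses the arrival-time distributions, whereas here they are fixed. Item-dependent activation in random order was used in [4].

We obtain the thresholds as a fixed point. The construction succeeds provided the expected time left at acceptance is below 0.284. Our main tool, Proposition 3, bounds this time by the first two moments of the acceptance probabilities. Lemma 4 then bounds the second moment.

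Throughout, decimals are exact unless described as rounded, and
$$c=0.716,\qquad \beta=1-c=0.284,\qquad \gamma=0.1703,\qquad \delta=0.632.$$
These constants satisfy
$$\gamma c+\tfrac{\delta}{2}c^2=0.283934096<\beta. \tag{1}$$

## 2. Window rules and two moment bounds

A *window rule* assigns to item $i$ a number $W_i\in[0,1]$ that is a function of $X_i$. It accepts the first arriving item with $U_i<W_i$. Define
$$S_i(s)=1-\mathbb E(W_i-s)^+,\qquad S(s)=\prod_jS_j(s),\qquad f_i(s)=\prod_{j\ne i}S_j(s).$$
Each $S_i$ is continuous, nondecreasing and concave.

Since $1-S_i(s)=\mathbb P(s\le U_i<W_i)$, the number $S(s)$ is the probability that nothing is accepted while the remaining time is at least $s$. Likewise, $f_i(s)$ is the probability of reaching item $i$ given $U_i=s$. Hence
$$Z_i:=\mathbb P(i\text{ is accepted}\mid X_i)=\int_0^{W_i}f_i(s)\,ds,\qquad \sum_i\mathbb EZ_i=1-S(0). \tag{2}$$

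Let $N$ be the expected remaining time at acceptance, counted as zero if nothing is accepted. Computing it from its tail probabilities, and then item by item, gives
$$N=\int_0^1(1-S(s))\,ds=\sum_i\mathbb E\int_0^{W_i}sf_i(s)\,ds. \tag{3}$$

A prime on a random variable denotes an independent copy.

**Proposition 3.** If a window rule satisfies $S(0)\ge\beta$ and $N\le\beta$, then
$$N\le\gamma\sum_i\mathbb EZ_i+\frac\delta2\sum_i\mathbb E\big[\max(Z_i,Z_i')^2\big].$$

We prove this in Sections 4–6. The other ingredient is a quadratic constraint on interim probabilities, in the spirit of Border's feasibility conditions [2].

**Lemma 4.** Every offline rule satisfies
$$\sum_i\mathbb EY_i\le1\qquad\text{and}\qquad\sum_i\mathbb E\big[\max(Y_i,Y_i')^2\big]\le1.$$

*Proof.* The first inequality holds because at most one index is selected.

For the second, let $V_i$ be the quantile of $Y_i$, with atoms split using fresh independent randomness. The $V_i$ are independent and uniform on $[0,1]$, and $Y_i$ is a nondecreasing function of $V_i$. Therefore
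$$\mathbb E\big[\max(Y_i,Y_i')^2\big]=2\,\mathbb E[V_iY_i^2].$$

Give item $i$ the score $(V_iY_i,V_i)$, ordered lexicographically. The score is strictly increasing in $V_i$, and almost surely there are no ties. Let $J$ be the item with the largest score, and put $P_i=\mathbb P(J=i\mid V_i)$.

Consider two independent copies of the whole instance. Given $V_i$, item $i$ of the first copy has the largest of all $2n$ scores with probability $V_iP_i^2$. The first copy contains the overall winner with probability $1/2$, so
$$\sum_i\mathbb E[V_iP_i^2]=\tfrac12.$$

Put $M=\sum_i\mathbb E[V_iY_i^2]$. Since $\mathbb P(I^*=i\mid X_i,V_i)=Y_i$,
$$M=\mathbb E\sum_i\mathbf 1\{I^*=i\}V_iY_i\le\mathbb E[V_JY_J]=\sum_i\mathbb E[V_iY_iP_i]\le\sqrt{M/2}.$$
The last step is Cauchy–Schwarz. Thus $M\le1/2$. ∎

## 3. Proof of Theorem 1

Let $\mathcal T$ be the set of functions $T:[0,1]\to\mathbb R$ with $T(0)=0$ and
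$$\beta(t-s)\le T(t)-T(s)\le t-s\qquad(s\le t).$$
It is convex, and it is compact in the uniform norm by the Arzelà–Ascoli theorem.

Given $(T_1,\dots,T_n,a)\in\mathcal T^n\times[0,c]$, consider the window rule
$$W_i=\max\{s\in[0,1]:T_i(s)\le aY_i\}.$$
Using this rule's $f_i$ and $N$, set
$$\widehat T_i(s)=\int_0^s\max\{\beta,f_i(r)\}\,dr,\qquad \widehat a=\min\{c,(a+\beta-N)^+\}.$$
This defines a map from $\mathcal T^n\times[0,c]$ to itself.

The map is continuous. Indeed, $T_i$ has slope at least $\beta$, so replacing $(T_i,a)$ by $(\widetilde T_i,\widetilde a)$ changes $W_i$ by at most
$$\big(\|T_i-\widetilde T_i\|_\infty+|a-\widetilde a|\big)/\beta.$$
The same bound then holds for the uniform change in $S_i$. By Schauder's theorem, the map has a fixed point. We examine the window rule at such a point.

**Step 1: $S(0)\ge\beta$.** By (2),
$$Z_i\le\widehat T_i(W_i)=T_i(W_i)\le aY_i\le cY_i.$$
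So $1-S(0)=\sum_i\mathbb EZ_i\le c$. It follows that $f_i\ge S\ge\beta$ on $[0,1]$, and hence $T_i(s)=\int_0^sf_i$.

**Step 2: $N\le\beta$.** If $N>\beta$, then $\widehat a=a$ forces $a=0$. All windows are then zero, so $N=0$, a contradiction.

**Step 3: $a=c$.** By Steps 1 and 2, Proposition 3 applies. Together with $Z_i\le cY_i$, Lemma 4 and (1), it gives
$$N\le\gamma c+\tfrac\delta2c^2<\beta.$$
Now $\widehat a=a$ forces $a=c$.

**Step 4: $Z_i=cY_i$.** We have $T_i(1)\ge\int_0^1S=1-N>c$. Therefore $W_i<1$ and
$$Z_i=T_i(W_i)=cY_i.$$
The condition $U_i<W_i$ is equivalent to $T_i(U_i)<cY_i$, which is the rule in the theorem. ∎

## 4. Reduction to a single window length

Proposition 3 follows from an inequality about one log-concave function. It describes an item whose window is $w$ with probability $q$ and zero otherwise.

**Lemma 5.** Let $w>0$ and $q\in[0,1]$. Let $f:[0,w]\to(0,1]$ be continuous, nondecreasing and log-concave. Put
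$$z=\int_0^wf(s)\,ds,\qquad K=\int_0^w(w-s)f(s)\,ds.$$
Suppose that
$$f(0)(1-qw)\ge\beta\qquad\text{and}\qquad w-z+qK\le\beta. \tag{4}$$
Then
$$\int_0^wsf(s)\,ds\le\gamma z+\delta\Big(1-\frac q2\Big)z^2.$$

*Proof of Proposition 3, assuming Lemma 5.* Fix $i$, and write $f,W,Z$ for $f_i,W_i,Z_i$. All $S_j$ are positive because $S(0)\ge\beta$. So $f$ is a product of positive, concave, nondecreasing functions, and is therefore log-concave and nondecreasing. Put
$$T(s)=\int_0^sf,\qquad K(s)=\int_0^sT=\int_0^s(s-r)f(r)\,dr.$$
Since $S(s)=f(s)\big(1-\mathbb E(W-s)^+\big)$, the two hypotheses of the proposition read
$$f(0)(1-\mathbb EW)\ge\beta,\qquad \int_0^1(1-f)+\mathbb EK(W)\le\beta. \tag{5}$$

Fix $w\in(0,1]$, let $z=T(w)$, and choose
$$q=\frac{\mathbb E[\min(Z,z)^2]}{z^2}=\mathbb E\left[\frac{T(\min(W,w))^2}{T(w)^2}\right]\in[0,1].$$

For $0\le s\le w$ we have
$$\frac{T(s)^2}{T(w)^2}\le\frac sw,\qquad \frac{T(s)^2}{T(w)^2}\le\frac{K(s)}{K(w)}. \tag{6}$$
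The first inequality holds because $T$ is convex with $T(0)=0$, so $T(s)/T(w)\le s/w\le1$. For the second, the ratio
$$\frac{T(s)^2}{K(s)}=\frac{\int_0^s2fT}{\int_0^sT}$$
is a weighted average of the nondecreasing function $2f$ over $[0,s]$. It is therefore nondecreasing in $s$.

Taking $s=\min(W,w)$ in (6) and averaging gives $qw\le\mathbb EW$ and $qK(w)\le\mathbb EK(W)$. Also $w-z\le\int_0^1(1-f)$. So (5) implies (4), and Lemma 5 yields
$$\int_0^wsf(s)\,ds\le\gamma z+\delta z^2-\frac\delta2\,\mathbb E[\min(Z,z)^2].$$
This also holds for $w=0$.

Now set $w=W'$, so that $z=Z'$, and take expectations. Since $\max(Z,Z')^2+\min(Z,Z')^2=Z^2+Z'^2$,
$$\mathbb E\int_0^Wsf(s)\,ds\le\gamma\,\mathbb EZ+\frac\delta2\,\mathbb E[\max(Z,Z')^2].$$
Summing over $i$ and using (3) proves the proposition. ∎

It remains to prove Lemma 5.

## 5. An inequality for log-concave functions

Define
$$g(d)=1-d-\frac{d^2}{12}-\frac{2d^3}{25}.$$

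**Lemma 6.** Let $h:[0,1]\to(0,1]$ be continuous, nondecreasing and log-concave, with $h(0)=1-d$ and $0\le d\le c$. Then
$$\int_0^1(4-6r)h(r)\,dr\ge g(d).$$

*Proof.* If $d=0$, then $h\equiv1$ and equality holds. Assume $d>0$, and put $L=-\ln(1-d)$.

**Reduction to capped exponentials.** Choose $\lambda\ge0$ with $h(2/3)=(1-d)e^{2\lambda/3}$, and let
$$h_\lambda(r)=\min\{1,(1-d)e^{\lambda r}\}.$$
By log-concavity and $h\le1$, we have $h\ge h_\lambda$ on $[0,2/3]$ and $h\le h_\lambda$ on $[2/3,1]$. The weight $4-6r$ changes sign at $2/3$, so it suffices to treat $h_\lambda$.

For $\lambda\le L$ the cap is inactive, and
$$\int_0^1(4-6r)h_\lambda\,dr=(1-d)\sum_{k\ge0}\frac{\lambda^k}{k!}\cdot\frac{2-2k}{(k+1)(k+2)}.$$
This is nonincreasing in $\lambda$, so we may assume $\lambda\ge L$.

Put $A=L-d$ and $B=L^2/2-L+d$. For $\lambda\ge L$, direct integration gives
$$\int_0^1(1-h_\lambda)\,dr=\frac A\lambda,\qquad \int_0^1r(1-h_\lambda)\,dr=\frac B{\lambda^2}>0.$$
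Therefore
$$\int_0^1(4-6r)h_\lambda\,dr=1-\frac{4A}\lambda+\frac{6B}{\lambda^2}\ge1-\frac{2A^2}{3B}.$$
It remains to show that
$$\Gamma(d):=\Big(1+\frac d{12}+\frac{2d^2}{25}\Big)B-\frac{2A^2}{3d}\ge0\qquad(0<d\le c).$$

**Reduction to $d=c$.** Let $H_k$ be the harmonic numbers. Put $b_1=0$ and $b_k=(H_{k-1}-1)/k$ for $k\ge2$. The expansion $L^2/2=\sum_{k\ge2}H_{k-1}d^k/k$ gives
$$B=\sum_{k\ge3}b_kd^k,\qquad \frac{A^2}d=\sum_{k\ge3}\frac{2k}{k+1}b_kd^k.$$
So for $k\ge3$ the coefficient of $d^k$ in $\Gamma$ is
$$\Gamma_k=\frac{b_{k-1}}{12}+\frac{2b_{k-2}}{25}-\frac{k-3}{3(k+1)}b_k.$$

The values $b_2,\dots,b_8$ are
$$0,\ \ \tfrac16,\ \ \tfrac5{24},\ \ \tfrac{13}{60},\ \ \tfrac{77}{360},\ \ \tfrac{29}{140},\ \ \tfrac{223}{1120}.$$
They give $\Gamma_3=\Gamma_4=0$, then $\Gamma_5,\Gamma_6,\Gamma_7>0$, and $\Gamma_8<0$. For $k\ge9$, since $kb_k$ is nondecreasing,
$$\frac{\Gamma_k}{b_k}\le\frac1{12}\cdot\frac98+\frac2{25}\cdot\frac97-\frac15<0.$$
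Hence $\Gamma(d)/d^7$ is nonincreasing on $(0,1)$, and it suffices to check $d=c$.

At $d=c$ we have $1.2587<L<1.2588$, so $A<0.5428$ and $B>0.2494$. The first term of $\Gamma(c)$ exceeds $1.1006\cdot0.2494>0.2744$. The subtracted term is less than $2(0.5428)^2/2.148<0.2744$. ∎

We will use a piecewise linear form of this bound. Let $\ell:[0,c]\to\mathbb R$ interpolate the following six points linearly.

| $\eta$ | 0 | 0.18 | 0.35 | 0.45 | 0.55 | 0.716 |
|---|---|---|---|---|---|---|
| $\ell(\eta)$ | 0.2119 | 0.275 | 0.3929 | 0.484 | 0.604 | 0.92 |

Its slopes lie in $(0,1)$ on the first three pieces and in $(1,2)$ on the last two.

**Lemma 7.** For $0\le\eta\le c$,
$$\varphi(\eta):=g\Big(1-\frac{\beta}{1-\eta}\Big)\ge\ell(\eta).$$

*Proof.* Write $x=\beta/(1-\eta)\in[\beta,1]$ and $d=1-x$. Then $dx/d\eta=x^2/\beta$, so
$$\varphi'=-g'(d)\,\frac{x^2}\beta,\qquad \varphi''=\big(-2g'(d)+xg''(d)\big)\frac{x^3}{\beta^2}.$$
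Since $-g'\ge1$ and $g''\ge-1$ on $[0,1]$, the function $\varphi$ is convex. It lies above each of its tangents.

For each piece of $\ell$, the table gives a tangent point $\xi$ and the values $\varphi(\xi)$, $\varphi'(\xi)$ rounded to six places. The last two columns are lower bounds for the tangent at the ends of the piece.

| Piece | $\xi$ | $\varphi(\xi)$ | $\varphi'(\xi)$ | Left end | Right end |
|---|---|---|---|---|---|
| $[0,0.18]$ | 0 | 0.211914 | 0.352833 | 0.21191 | 0.27542 |
| $[0.18,0.35]$ | 0.30 | 0.359492 | 0.686126 | 0.27715 | 0.39379 |
| $[0.35,0.45]$ | 0.40 | 0.438532 | 0.910653 | 0.39299 | 0.48406 |
| $[0.45,0.55]$ | 0.48 | 0.521511 | 1.181662 | 0.48606 | 0.60422 |
| $[0.55,0.716]$ | 0.60 | 0.701041 | 1.896618 | 0.60620 | 0.92104 |

Each tangent is above $\ell$ at both ends of its piece, and hence on the whole piece. ∎

## 6. Proof of Lemma 5

For $y\in[0,1]$ and $\eta\in[0,c]$, write $\ell=\ell(\eta)$ and define
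$$\nu=\gamma-\tfrac\delta2\eta y,\qquad D=6(1-y)+\eta(2y+\ell)\ge0,\qquad R=4y-\ell-6\delta y^2.$$

**Lemma 8.** The function $Q:=y\nu D-\beta R$ is nonnegative on $[0,1]\times[0,c]$.

*Proof.* Expanding gives $Q=a_0+a_1y+a_2y^2+a_3y^3$, where
$$\begin{aligned}
a_0&=0.284\,\ell, & a_1&=-0.1142+0.1703\,\eta\ell,\\
a_2&=0.055128-1.5554\,\eta-0.316\,\eta^2\ell,\qquad & a_3&=0.632\,\eta(3-\eta).
\end{aligned}$$

**It suffices to consider $y\ge1/2$.** The derivative $\partial_yQ$ is convex in $y$. At $y=0$ it equals $a_1$, which is negative because $\eta\ell\le0.716\cdot0.92$. At $y=1/2$ it equals
$$a_1+a_2+\tfrac34a_3\le-0.059+(0.1703-0.1334)\eta<0.$$
So $Q$ is decreasing in $y$ on $[0,1/2]$.

**It suffices to consider the six knots of $\ell$.** Fix $y\ge1/2$. On a piece where $\ell$ has slope $b$,
$$\partial_\eta^2Q=y\big[\,2b(\gamma-\delta\eta y)-\delta y(2y+\ell)\,\big].$$
The subtracted term is at least $0.316\cdot1.2119>0.38$. On the first three pieces, the first term is at most $2\gamma<0.35$. On the last two pieces $\eta\ge0.45$, so the first term is at most $4(\gamma-0.225\,\delta)<0.12$. Thus $Q$ is concave in $\eta$ on each piece.

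**The six knots.** At each knot, let $p(y)=p_0+p_1y+p_2y^2+p_3y^3$ be the polynomial $1000\,Q$ with its coefficients rounded down to two places. Then $1000\,Q\ge p$ for $y\ge0$. The table lists these cubics together with a test point $y_0$.

| $\eta$ | $p_0$ | $p_1$ | $p_2$ | $p_3$ | $y_0$ | $p(y_0)\ge$ | $\lvert p'(y_0)\rvert\le$ | $p_2+2p_3y_0\ge$ |
|---|---|---|---|---|---|---|---|---|
| 0 | 60.17 | −114.20 | 55.12 | 0 | 1 | 1.09 | 3.96 | 55 |
| 0.18 | 78.10 | −105.78 | −227.66 | 320.80 | 0.64 | 1.24 | 2.99 | 182 |
| 0.35 | 111.58 | −90.79 | −504.48 | 586.18 | 0.65 | 0.40 | 3.64 | 257 |
| 0.45 | 137.45 | −77.11 | −675.78 | 725.22 | 0.67 | 0.54 | 6.01 | 296 |
| 0.55 | 171.53 | −57.63 | −858.08 | 851.62 | 0.70 | 2.83 | 7.07 | 334 |
| 0.716 | 261.28 | −2.02 | −1207.58 | 1033.53 | 0.78 | 15.4 | 0.56 | 404 |

In every row, for $y\ge0$ and $u=y-y_0$,
$$p(y)=p(y_0)+p'(y_0)u+(p_2+2p_3y_0+p_3y)u^2\ge0.4-8|u|+55u^2.$$
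The right side is positive because $8^2<4\cdot0.4\cdot55$. ∎

*Proof of Lemma 5.* Put $y=z/w\in(0,1]$, $\eta=qw$ and $C=\int_0^wsf(s)\,ds$.

The first condition in (4) gives $\eta\le c$ and $f(0)\ge\beta/(1-\eta)$. Apply Lemma 6 to $h(r)=f(wr)$. Since $g$ is decreasing, Lemma 7 then gives $4y-6C/w^2\ge\ell$. As $K=wz-C$, we obtain
$$C\le\frac{w^2(4y-\ell)}6,\qquad K\ge\frac{w^2(2y+\ell)}6. \tag{7}$$

The bound on $K$ and the second condition in (4) give
$$wD\le6\beta. \tag{8}$$
The desired upper bound on $C$ equals $wy\nu+\delta w^2y^2$. By (7), it is therefore enough to prove
$$wR\le6y\nu. \tag{9}$$

**Case $\nu\ge0$.** Lemma 8 and (8) give
$$\beta wR\le y\nu\,wD\le6\beta y\nu,$$
which is (9).

**Case $\nu<0$.** Lemma 8 now gives $R\le0$. Since $w\ge\eta$, we have $wR\le\eta R$. So it suffices to prove $\eta R\le6y\nu$, which is equivalent to
$$4\eta-\frac{\eta\ell}y-3\delta\eta y\le6\gamma. \tag{10}$$

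In this case $\eta\ge\eta y>2\gamma/\delta$, and $0.538<2\gamma/\delta<0.539$. We use $1/y\ge2.4-1.44y$, which follows from $(1.2y-1)^2\ge0$. Since $3\delta-1.44\,\ell>0$, the left side of (10) is at most
$$4\eta-2.4\,\eta\ell-(3\delta-1.44\,\ell)\,\eta y\ \le\ 4\eta-(2.4\,\eta-0.777)\,\ell-6\gamma.$$

On $[0.45,c]$ we have $\ell\ge1.9\,\eta-0.441$, as one checks at the three knots. Also $2.4\,\eta-0.777>0$. Hence
$$4\eta-(2.4\,\eta-0.777)\,\ell\le-4.56\,\eta^2+6.5347\,\eta-0.342657<2,$$
where the last step maximizes the quadratic over all real $\eta$. The left side of (10) is thus less than $2-6\gamma$, which is less than $6\gamma=1.0218$. ∎

This completes the proofs of Proposition 3 and Theorem 1.

## 7. Comparison with the two-stage algorithm of [11]

Li [11] suggests, on numerical evidence, that the true ratio of the two-stage running-maximum algorithm may be near 0.718. The following instance shows that its ratio is below 0.7134. So no sharper analysis of that algorithm, with its stated parameters, can reach 0.716.

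Let $X_1$ equal $0.595$ with probability $1/3$ and $0.32$ otherwise. Its mean is $m=247/600$. Let $X_2$ equal $1/\varepsilon$ with probability $\varepsilon(1-m)/(1-\varepsilon m)$ and zero otherwise. Then $\mathbb E X^*=1$.

The thresholds of [11] give the two values of $X_1$ windows of lengths $0.8$ and $0.16$. The value $1/\varepsilon$ is accepted whenever it is reached. As $\varepsilon\to0$, the expected reward tends to
$$\frac{0.595\cdot0.8}3+\frac{2\cdot0.32\cdot0.16}3+(1-m)\Big(1-\frac{0.8^2}6-\frac{0.16^2}3\Big)=0.71335\ldots$$

This instance also exposes a gap in the proof in [11]. Its "Deterministic Master Reduction" uses the inequality
$$(1-\mathbb E\widetilde X^*)\,\mathbb E\tau\ \ge\ \mathbb E\big[(1-\widetilde X^*)\,\mathbb E[\tau\mid\widetilde X]\big],$$
where $\widetilde X$ denotes the truncated values and $\tau$ the stopping time. Both factors on the right are nonincreasing in $\widetilde X$, so Harris's inequality gives the opposite direction. On the instance above, the reduction asserts a limiting reward of at least
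$$\tfrac13(0.7514)+\tfrac23(0.722496)>0.732,$$
which is false.

The example does not refute the stated ratio 0.7005, and we have used that number as the benchmark. None of our proofs depends on [11].
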